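\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\cR{{\mathcal R}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\cH{{\mathcal H}}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\de{\delta}
\def\su{\subset}
\def\se{\setminus}
\def\vol{\operatorname{vol}}
\def\sing{\operatorname{sing}}
\def\udim{\overline{\dim}\,}

\begin{document}
\title{Rectifiable cuts in Tarski's circle squaring problem and in Hilbert's third problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a disc and a square of equal area are equidecomposable by translations with pieces that, outside a compact set of arbitrarily small dimension, are locally bounded by finitely many segments and circular arcs. In particular, the boundaries of the pieces have Hausdorff dimension at most $1$. The analogous statement holds for any two sets in $\rr^n$ $(n\ge2)$ covered by Laczkovich's equidecomposition theorem. A countable exceptional set, on the other hand, never helps. We also find the complete invariants for translational equidecomposability of polytopes with pieces of finite perimeter. It follows that any two polytopes of equal volume, such as a cube and a regular tetrahedron, can be dissected into each other by cuts of finite total area.
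\end{abstract}

\noindent\textbf{MSC Classification (2020):} Primary: 52B45, Secondary: 28A75, 03E15

\section{Introduction and main results}
Dehn's solution of Hilbert's third problem shows that a regular tetrahedron cannot be cut into finitely many polyhedra that form a cube \cite{D}. Dubins, Hirsch and Karush proved that a disc cannot be cut along Jordan curves into pieces that form a square \cite{DHK}. Both obstructions disappear if the pieces are arbitrary. Indeed, by Laczkovich's solution of Tarski's problem, two bounded subsets of $\rr^n$ of the same positive measure are equidecomposable by translations whenever their boundaries have upper box dimension less than $n$ (\cite{L1}, \cite{L2}).

Thus the invariants depend on the ring of sets from which the pieces are taken. Kiss and Laczkovich \cite{KL} made the ring of polygons smaller by prescribing the directions of the sides, and determined the new invariants that arise. Here we ask the opposite question: how little must the ring be enlarged for the invariants to disappear?

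It is known that the pieces in Laczkovich's theorem can be Lebesgue measurable (Grabowski, M\'ath\'e and Pikhurko \cite{GMP}), and even Borel if the two sets are Borel (Marks and Unger \cite{MU}). The closest earlier result we know of is due to M\'ath\'e, Noel and Pikhurko \cite{MNP}. They obtained pieces whose boundaries have upper box dimension less than $n$, with the bound $1.987$ for the disc and the square.

Throughout the paper $n\ge2$. We write $\udim$ for the upper box dimension and $\cH^{n-1}$ for the Hausdorff measure. A {\it box} is a set $\prod_{i=1}^n[a_i,b_i)$. A family $\cR$ of bounded Jordan measurable subsets of $\rr^n$ is an {\it admissible ring} if it contains the boxes and is closed under unions, differences and translations. Two sets are {\it equidecomposable} if the first has a finite partition such that suitable translates of the pieces form a partition of the second. We write $A\sim_\cR B$ if the pieces can be taken from $\cR$.

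Let $X$ be a bounded set. A point is {\it regular} for $X$ if $X$ agrees with a member of $\cR$ in a neighbourhood of the point. The remaining points form a compact set, the {\it singular set} $\sing_\cR X$. By compactness, it is empty if and only if $X\in\cR$. Our first main result is the following.

\begin{theorem}\label{t1}
Let $A,B\su\rr^n$ be bounded sets of the same positive measure such that $\udim\partial A<n$ and $\udim\partial B<n$. Let $\cR$ be the smallest admissible ring containing $A$ and $B$, and let $\ep>0$. Then $A$ and $B$ are equidecomposable with pieces $A_i$ satisfying
$$\udim(\sing_\cR A_i)\le\ep .$$
If $A$ and $B$ are Borel, then the pieces can be chosen Borel. If $A$ and $B$ are convex, then we may also require $\udim\partial A_i\le n-1+\ep$.
\end{theorem}

\begin{cor}\label{c1}
For every $\ep>0$, a disc and a square of equal area are equidecomposable with Borel pieces having the following property. There is a compact set $K$ with $\udim K\le\ep$ such that, near every point outside $K$, the boundaries of the pieces are contained in finitely many segments and circles. These boundaries have Hausdorff dimension at most $1$, and upper box dimension at most $1+\ep$.
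\end{cor}

The boundaries cannot all have finite length (see Remark \ref{r2}). The singular sets cannot be much smaller either:

\begin{theorem}\label{t2}
Let $\cR$ be an admissible ring, and let $A,B\in\cR$ have positive measure. If $A$ and $B$ are equidecomposable with pieces whose singular sets are countable, then $A\sim_\cR B$.
\end{theorem}

For polytopes we can decide exactly when cuts of finite area suffice. By a {\it polytope} we mean a finite union of $n$-dimensional simplices. If $u$ is a unit vector, then $\nu_u(P)$ denotes the area of the part of $\partial P$ with outer normal $u$, minus the area of the part with outer normal $-u$.\begin{theorem}\label{t3}
For polytopes $A,B\su\rr^n$ the following are equivalent.
\begin{enumerate}[{\rm (i)}]
\item Apart from null sets, $A$ and $B$ are equidecomposable with pieces of finite perimeter.
\item $\vol A=\vol B$, and $\nu_u(A)=\nu_u(B)$ for every unit vector $u$.
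\item For every $\ep>0$ there are compact sets $A_1,\ldots,A_k$ and vectors $v_1,\ldots,v_k$ such that $A=\bigcup A_i$ and $B=\bigcup(A_i+v_i)$, where in both unions the sets have disjoint interiors. Moreover, $\cH^{n-1}(\partial A_i)<\infty$, and $A_i$ agrees locally with a polytope outside a compact set of upper box dimension at most $\ep$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{c2}
Any two polytopes of equal volume have decompositions as in {\rm (iii)} of Theorem \ref{t3}, if the pieces may be moved by reflections in points as well as by translations.
\end{cor}

\begin{remarks}\label{r1}
1. In the plane, (ii) is the classical condition of Hadwiger and Glur \cite{HG}. In higher dimensions polyhedral pieces require further conditions, one for each Hadwiger invariant of degree $1,\ldots,n-2$ (\cite{JT}, \cite{S}). By Theorem \ref{t3}, pieces of finite perimeter preserve none of these further conditions. By Corollary \ref{c2}, they do not preserve the Dehn invariant either.

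2. Consider a ring of polygons with sides of given directions, the directions of the axes among them. With the half-open convention of Section \ref{s6} it is an admissible ring. By Theorem \ref{t2}, the invariants found in \cite{KL} remain complete if the pieces are allowed countably many singular points. By Theorem \ref{t1}, only the area remains if singular sets of dimension $\ep$ are allowed.
\end{remarks}

Following \cite{MU}, we obtain equidecompositions from bounded integer valued flows; that is, from representations
\begin{equation}\label{e1}
1_A-1_B=\sum_{s\in S}(1-T^s)f_s,
\end{equation}
where $S$ is a finite set of vectors and $T^sf(x)=f(x-s)$. We construct the flows in a different way, using neither discrepancy estimates nor rounding. We cancel most of $1_A-1_B$ by cutting and translating, pack what is left into a small cube, and repeat. During this process the cube travels along a self-similar network, so the flows of distant stages never meet. The scaling ratios are algebraic integers whose conjugates have modulus at most slightly above $1$, an idea familiar from Pisot substitutions.

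In Section \ref{s2} we pass from \eqref{e1} to equidecomposability. Section \ref{s3} contains three combinatorial lemmas, which are used in Section \ref{s4} to construct the flows. Theorem \ref{t1} is proved in Section \ref{s5}, Theorem \ref{t3} and Corollary \ref{c2} in Section \ref{s6}, and Theorem \ref{t2} in Section \ref{s7}.

\section{The subtraction law}\label{s2}
From now on, a {\it function} is a bounded, integer valued function on $\rr^n$ with bounded support. If $\cR$ is an admissible ring, then $\cF(\cR)$ denotes the group generated by the indicator functions of its members. A function $f$ belongs to $\cF(\cR)$ if and only if its level sets $\{f=t\}$ $(t\ne0)$ belong to $\cR$.

The next lemma is Zylev's argument \cite{Z}; see \cite{KKT} for a recent account.

\begin{lemma}\label{l1}
Let $\cR$ be an admissible ring, $A,B\in\cR$ and $\vol A>0$. If \eqref{e1} holds with $f_s\in\cF(\cR)$, then $A\sim_\cR B$.
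\end{lemma}

\begin{proof}
The classes $[X]$ of $\sim_\cR$ form a commutative semigroup, addition being the union of disjoint representatives. We need two simple facts. First, $\sum1_{X_i}=\sum1_{Y_k}$ implies $\sum[X_i]=\sum[Y_k]$, as one sees by cutting the sets into the atoms of the ring they generate. Second, if $\vol X<\vol Y$, then $[Y]=[X]+[Y']$ for some $Y'\in\cR$. Indeed, a fine enough grid has more boxes contained in $Y$ than boxes meeting $X$.

Write each $f_s$ as a signed sum of indicator functions. The first fact and \eqref{e1} give $[A]+c_1+\ldots+c_k=[B]+c_1+\ldots+c_k$ for some classes $c_i$. After further cutting we may assume that $\vol c_i<(\vol A)/2$. We cancel the $c_i$ one by one. So it is enough to show that $a+c=b+c$ and $\vol c<(\vol a)/2$ imply $a=b$.

Sorting the pieces of an equidecomposition by their origin and destination, we obtain classes with
$$a=u+a',\qquad b=u+b',\qquad c=a'+c'=b'+c'.$$
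Here $\vol u\ge\vol a-\vol c>\vol c'$, so $u=u'+c'$ for some $u'$. Therefore $a=u'+c'+a'=u'+c'+b'=b$.
\end{proof}

\section{Three combinatorial lemmas}\label{s3}
In this section and the next, distances are measured in the maximum norm $|\cdot|$. The standard basis is $e_1,\ldots,e_n$.

For an integer $d\ge2$ let $\theta=\theta_d\in(0,1/2)$ be the root of
$$\theta^d+2\theta=1 .$$
Note that $\theta_d\to1/2$ as $d\to\infty$.

Let $V\su\rr^n$ be a finite set. Let $M$ consist of the numbers $1$, $\sqrt2-1$, $2-\sqrt2$ and of the nonzero fractional parts of the coordinates of the elements of $V$. We put
\begin{equation}\label{e2}
S=\{\pm\theta^i\mu e_l\colon 0\le i<d,\ \mu\in M,\ 1\le l\le n\}.
\end{equation}
The group $\Gamma$ generated by $S$ contains $V$, and $\theta\Gamma\su\Gamma$. For $v\in\Gamma$ let $\|v\|$ be the least number of elements of $S$ having sum $v$. If $v$ is parallel to a coordinate axis, then these elements are parallel to the same axis.

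\begin{lemma}\label{l2}
We have $\|\theta^is\|\le3^{1+i/(d-1)}$ for every $s\in S$ and $i\ge0$.
\end{lemma}

\begin{proof}
If $i\ge d$, then $\theta^i=\theta^{i-d}-2\theta^{i-d+1}$. By induction, every $\theta^i$ is a sum of at most $3^{i/(d-1)}$ of the numbers $\pm1,\pm\theta,\ldots,\pm\theta^{d-1}$. The lemma follows.
\end{proof}

A {\it path} is a sequence of distinct points $a_0,\ldots,a_t$ such that $s_i=a_{i+1}-a_i\in S$ for every $i<t$. For every function $g$ we have
\begin{equation}\label{e3}
(T^{a_0}-T^{a_t})g=\sum_{i<t}(1-T^{s_i})T^{a_i}g .
\end{equation}
In this section and the next, a set is {\it connected} if any two of its points are joined by a path in the set. A connected set $P$ {\it carries} the vector $v$ if $P\cup(P+v)$ is connected. We put $R=10n+7$.

\begin{lemma}\label{l3}
There is a constant $C$, depending only on $S$, with the following property. Let $W\su\Gamma$ be a finite nonempty set of nonzero vectors, each parallel to a coordinate axis and of norm at most $1/2$. Put $L=\sum_{v\in W}\|v\|$. Then there is a connected set $P\su[0,R]^n$ such that $0\in P$, $\#P\le CL$, distinct points of $P$ are at distance at least $1/(CL)$, and $P$ carries every $v\in W$.
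\end{lemma}

\begin{proof}
Let $\tau_t$ be the fractional part of $t\sqrt2$. Then $\tau_{t+1}-\tau_t$ equals $\sqrt2-1$ or $\sqrt2-2$. The distance of $q\sqrt2$ from $\zz$ is at least $1/(4q)$ for every positive integer $q$. Hence $\tau_0,\ldots,\tau_{3L}$ are at distance at least $1/(12L)$ from each other.

Fix $l$, and choose $l'\ne l$. We first construct a set $P_l$ that serves the vectors of $W$ parallel to $e_l$. We write $(x;t)$ for the point $xe_l+\tau_te_{l'}$, and call $t$ its height. Note that $(x;t+1)-(x;t)\in S$. We put into $P_l$ the two {\it posts}
$$\{(0;t)\colon0\le t\le3L\}\qquad\text{and}\qquad\{(6;t)\colon0\le t\le3L\}.$$

Let $v=ye_l\in W$ and $p=\|v\|$. Write $v$ as a sum of $p$ elements of $S$, with partial sums $y_0e_l=0,y_1e_l,\ldots,y_pe_l=v$. We may assume that $|y_i|\le1$ for every $i$: always take next a summand whose sign is opposite to that of the current sum, if there is one. Assign to $v$ the heights $t,\ldots,t+p+1$, where different vectors receive disjoint ranges of heights in $[0,3L]$. We put into $P_l$ the {\it arm} consisting of the points
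\begin{gather*}
(1;t),\ (2;t),\ (3;t),\\
(3+y_{i-1};t+i),\ (3+y_i;t+i)\qquad(i=1,\ldots,p),\\
(3+y;t+p+1),\ (4+y;t+p+1),\ (5+y;t+p+1).
\end{gather*}
The arm is a path, and its first point is one step from the first post. Its last point is one step from $(6;t+p+1)+v\in P_l+v$. Points of $P_l$ of the same height are at distance at least $\min(1/2,\min_{s\in S}|s|)$. Also, $P_l\su[0,6]^n$.

Put $z_l=(10l,1,\ldots,1)$. Let $G$ be the set of those integer points of $[0,R]^n$ that lie outside all the cubes $z_l+(-1,7)^n$. Since $n\ge2$, the set $G$ is connected. It contains $0$, and its distance from every $z_l+P_l$ is at least $1$. It also contains the points $z_l-e_{l'}$ and $z_l+6e_l-e_{l'}$, which are one step from the two posts of $z_l+P_l$. Thus $P=G\cup\bigcup_l(z_l+P_l)$ satisfies the requirements.
\end{proof}

The last lemma is classical in the theory of switching networks \cite{B}.

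\begin{lemma}\label{l4}
Let $X_1,\ldots,X_r$ be finite nonempty sets. Every permutation $\pi$ of $X_1\times\ldots\times X_r$ is the composition of $2r-1$ permutations which change, respectively, only the coordinates $1,2,\ldots,r,\ldots,2,1$.
\end{lemma}

\begin{proof}
Let $r>1$ and $Y=X_2\times\ldots\times X_r$. Form a bipartite multigraph on two copies of $Y$ by drawing, for every $(x,y)$, an edge from $y$ to $y'$, where $\pi(x,y)=(x',y')$. This graph is regular of degree $\#X_1$. By K\H{o}nig's theorem, its edges have a proper colouring by the elements of $X_1$. If $c$ is the colour of the edge belonging to $(x,y)$, then we send
$$(x,y)\mapsto(c,y)\mapsto(c,y')\mapsto(x',y').$$
All three maps are permutations. For each fixed $c$ the middle one is a permutation of $Y$, and we apply induction on $r$.
\end{proof}

\section{Construction of the flows}\label{s4}
We write $D_\la g(x)=g(x/\la)$; thus $D_\la T^v=T^{\la v}D_\la$. Let $0<\la<1$ and $\sigma>0$. A {\it scheme of ratio $\la$ and exponent $\sigma$} for a function $h$ consists of a rooted tree, a finite set $V\su\rr^n$, and functions $h_c$ and $g_{c,v}$, where $c$ is a node and $v\in V$. We require the following.
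\begin{enumerate}[(S1)]
\item The functions $h_c$ and $g_{c,v}$ are uniformly bounded and vanish outside a common cube. At the root we have $h_c=h$.
\item The number of children of a node is bounded, and the number of nodes of depth $j$ is $O(\la^{-\sigma j})$.
\item For every node $c$,
$$h_c=\sum_{c'\text{ child of }c}D_\la h_{c'}+\sum_{v\in V}(1-T^v)g_{c,v}.$$
\end{enumerate}
A {\it term of level $j$} is a translate of $D_\la^jh_c$ or of $D_\la^jg_{c,v}$, where $c$ has depth $j$.

Iterating (S3) requires infinitely many translations, and gives no bound on the resulting sums. The following proposition removes both defects.

\begin{proposition}\label{p1}
For every $0<\sigma<n$ and $0<\ep<1$ there is an integer $d\ge2$ with the following property. Suppose that $h$ has a scheme of exponent $\sigma$ whose ratio $\la$ is a power of $\theta_d$. Then there are a finite set $S\su\rr^n$, bounded functions $f_s$ $(s\in S)$ and a compact set $K$ with $\udim K\le\ep$ such that
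$$h=\sum_{s\in S}(1-T^s)f_s$$
everywhere. Each $f_s$ is the sum of a series of terms, only finitely many of which are nonzero at any given point. Moreover,
\begin{enumerate}[{\rm (a)}]
\item every point outside $K$ has a neighbourhood in which all but finitely many of these terms vanish;
\item the number of terms of level $j$ is $O(\la^{-(\sigma+\ep)j})$;
\item for $0<\de<1$, the supports of all the terms whose level $j$ satisfies $\la^j\le\de$ can be covered by $O(\de^{-\sigma-\ep})$ cubes of side $\de$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta=\ep/8$. Choose integers $m>b\ge2$ such that
$$\sigma<n(1-b/m)<\sigma+\ep/2 .$$
Then choose $d$ so large that, with $\theta=\theta_d$,
\begin{equation}\label{e4}
9^{m/(d-1)}<2^\eta\qquad\text{and}\qquad\theta^{-\sigma m}<2^{n(m-b)}.
\end{equation}
Let a scheme of ratio $\la=\theta^\ell$ be given, and define $S$ from $V$ by \eqref{e2}.

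\medskip
{\bf I. The network.}
Let $k$ be a large multiple of $\ell$, and put $\rho=\theta^k$ and $U=[-4R,4R]^n$. Apply Lemma \ref{l3} to $W=\rho S$, and denote the resulting set by $E$. By Lemma \ref{l2}, here $L=O(3^{k/(d-1)})$, and $3^{1/(d-1)}<\theta^{-\eta}$ by \eqref{e4}. So we can fix $k$ such that
\begin{itemize}
\item $\#E\le\rho^{-\eta}$ and $\rho U\su[-1/4,1/4]^n$;
\item the cubes $a+\rho U$ $(a\in E)$ are pairwise disjoint.
\end{itemize}
From now on the implied constants may depend on everything chosen so far, but not on the stage $j$.

Put $E_0=\{0\}$, $E_j=E+\rho E+\ldots+\rho^{j-1}E$ and $Z_j=E_j+\rho^jU$. Since $Z_1\su U$, the compact sets $Z_j$ decrease. The cubes $a+\rho^jU$ $(a\in E_j)$ are pairwise disjoint, and there are at most $\rho^{-\eta j}$ of them. Thus $K=\bigcap_jZ_j$ satisfies $\udim K\le\eta$.

The set $E$ carries $\rho s$ for every $s\in S$. Hence $E+\rho P$ is connected whenever $P$ is. By induction,
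\begin{equation}\label{e5}
\text{if $P$ is connected, then so is $E_j+\rho^jP$.}
\end{equation}
Note that this set contains $\rho^jP$, as $0\in E$.

Let
$$w=-\frac{2R}{1-\rho}\,e_1\qquad\text{and}\qquad I=\{\rho w-te_1\colon t=0,1,\ldots,2R\}.$$
Then $I$ is a path from $\rho w$ to $w$. The compact set $Y=(w+[0,R]^n)\cup I$ lies in the interior of $U$. It is also disjoint from $Z_2$. Indeed, every point of $Y$ other than $\rho w$ has first coordinate at most $-1$, and so is not even in $Z_1$. The point $\rho w$ lies in $\rho U$, but not in $Z_2\cap\rho U=\rho Z_1$. Therefore there is an $r_0>0$ with $Y+[-r_0,r_0]^n\su U\se Z_2$. Since $Z_{j+2}=E_j+\rho^jZ_2$, it follows that
\begin{equation}\label{e6}
E_j+\rho^j\bigl(Y+[-r_0,r_0]^n\bigr)\su Z_j\se Z_{j+2}.
\end{equation}

\medskip
{\bf II. A change of ratio.}
Put $\La=\rho^m=\la^N$, where $N=mk/\ell$. Iterate (S3) $N$ times. The translation vectors that occur belong to the finite set $\bigcup_{i<N}\la^iV\su\Gamma$, and by \eqref{e3} we can break them into steps from $S$. We obtain a scheme for $h$ of ratio $\La$ and exponent $\sigma$ in which $V=S$.

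A term of level $j$ of the new scheme is the sum of boundedly many terms of the old one. Their levels lie between $jN$ and $(j+1)N$, and they are supported in a common cube of side $O(\La^j)$. All the supports below will be estimated through these cubes. So it is enough to prove the proposition for the new scheme. We write $D=D_\La$.

\medskip
{\bf III. Packing.}
For integers $0\le i_1<i_2$ let
$$\Sigma(i_1,i_2)=\Bigl\{\sum_{i_1\le i<i_2}\theta^i\omega_i\colon\omega_i\in\{0,1\}^n\Bigr\}.$$
Since $\theta<1/2$, different digit sequences give points at distance at least $\theta^{i_2}(1-2\theta)$. All these points have norm at most $2\theta^{i_1}$.

There are $O(\theta^{-\sigma mkj})$ nodes of depth $j$, while $\Sigma(bkj,mkj)$ has $2^{n(m-b)kj}$ elements. By \eqref{e4}, if $j$ is large, then we can assign distinct points $p_c\in\Sigma(bkj,mkj)$ to the nodes $c$ of depth $j$. We put
$$y_j=\sum_{c\text{ of depth }j}T^{p_c}D^jh_c .$$
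The summands have supports of diameter $O(\La^j)$, and the distances between the points $p_c$ are at least $(1-2\theta)\La^j$. Thus the functions $y_j$ are uniformly bounded.

We claim that for every large $j$ we have
\begin{equation}\label{e7}
y_j-y_{j+1}=\sum_{v\in W_j}(1-T^v)z_v,
\end{equation}
where $W_j$ is a finite set of nonzero vectors parallel to the axes, and the following hold.
\begin{enumerate}[(P1)]
\item The functions $z_v$ are sums of altogether $O(\La^{-\sigma j})$ terms of levels $j$ and $j+1$, and $\sum_v(|z_v|+|T^vz_v|)$ is bounded independently of $j$.
\item The functions $y_j$, $y_{j+1}$, $z_v$ and $T^vz_v$ vanish outside $\rho^jB_j$, where $B_j$ is a cube centred at $0$ of side $O(\rho^{(b-1)j})$. Also $\rho^{-j}W_j\su B_j$.
\item $\rho^{-j}W_j\su\Gamma$ and $\sum_{v\in W_j}\|\rho^{-j}v\|=O(\rho^{-\eta j})$.
\end{enumerate}

Indeed, by (S3),
$$y_j=\sum_{c}\ \sum_{c'\text{ child of }c}T^{p_c}D^{j+1}h_{c'}+\sum_{s\in S}(1-T^{\La^js})\sum_cT^{p_c}D^jg_{c,s},$$
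where $c$ runs through the nodes of depth $j$. The second sum has the required form. It remains to move each function $D^{j+1}h_{c'}$ from $p_c$ to $p_{c'}$.

Both points belong to $\Sigma=\Sigma(bkj,mk(j+1))$. Divide the nodes of depth $j+1$ into a bounded number of classes, each containing at most one child of any node. For a fixed class the map $p_c\mapsto p_{c'}$ is injective, and so it extends to a permutation of $\Sigma$.

Split the indices $bkj\le i<mk(j+1)$ into $d-1$ blocks, each having at most $1+mk(j+1)/(d-1)$ elements. Then $\Sigma$ is the product of $n(d-1)$ factors, where a factor consists of the digits of one block in one coordinate. By Lemma \ref{l4}, our permutation can be carried out in a bounded number of rounds, each changing only one factor.

Moving a function $g$ from $p$ to $p+v$ contributes $(1-T^v)T^pg$ to \eqref{e7}. Before and after each round, the members of a class occupy distinct points of $\Sigma$. These points are at distance at least $(1-2\theta)\La^{j+1}$ from each other, and have norm at most $2\rho^{bj}$. This proves (P1) and (P2).

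Each displacement has the form $\sum_i\omega_i\theta^ie_l$, where $i$ runs through a block and $\omega_i\in\{0,\pm1\}$. Together with the vectors $\La^js$, this gives $O(3^{mkj/(d-1)})$ vectors. All the exponents $i$ are at least $kj$. So, by Lemma \ref{l2}, each of these vectors $v$ satisfies $\|\rho^{-j}v\|=O(j\,3^{mkj/(d-1)})$. Now (P3) follows, since $9^{mk/(d-1)}<2^{\eta k}<\rho^{-\eta}$ by \eqref{e4}.

\medskip
{\bf IV. Routing.}
Let $j$ be large. By (P2) and (P3), Lemma \ref{l3} applies to $\rho^{-j}W_j$. Let $P_j$ be the resulting set. It has $O(\rho^{-\eta j})$ elements, and their distances are at least a constant times $\rho^{\eta j}$. We put $w_j=\rho^jw$ and
$$X_j=E_j+\rho^j(w+P_j),\qquad X_j'=E_j+\rho^jI .$$
These sets have $O(\rho^{-2\eta j})$ elements.

The side of $B_j$ is $O(\rho^j)$. Therefore, if $j\ge j_0$ with a suitable $j_0$, then the cubes
\begin{equation}\label{e8}
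a+\rho^jB_j\qquad(a\in X_j)
\end{equation}
are pairwise disjoint. By \eqref{e6}, they lie in $Z_j\se Z_{j+2}$. The same is true with $X'_j$ in place of $X_j$. By \eqref{e7},
$$T^{w_j}y_j-T^{w_{j+1}}y_{j+1}=\sum_{v\in W_j}(T^{w_j}-T^{w_j+v})z_v+(T^{w_j}-T^{w_{j+1}})y_{j+1}.$$

The set $P_j$ carries $\rho^{-j}v$ for every $v\in W_j$. So, by \eqref{e5}, there is a path from $w_j$ to $w_j+v$ in $X_j\cup(X_j+v)$. Similarly, there is a path from $w_j$ to $w_{j+1}$ in $X_j'$. Applying \eqref{e3} along these paths we obtain
\begin{equation}\label{e9}
T^{w_j}y_j-T^{w_{j+1}}y_{j+1}=\sum_{s\in S}(1-T^s)f_s^{(j)} .
\end{equation}
The points of a path are distinct. Consequently,
$$\sum_{s\in S}|f_s^{(j)}|\le\sum_{a\in X_j}T^a\sum_{v\in W_j}\bigl(|z_v|+|T^vz_v|\bigr)+\sum_{a\in X_j'}T^a|y_{j+1}| .$$
By (P1), (P2) and the disjointness of the cubes \eqref{e8}, the right hand side is bounded independently of $j$. It vanishes outside $Z_j\se Z_{j+2}$.

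Every point belongs to at most two of the sets $Z_j\se Z_{j+2}$. Hence $f_s=\sum_{j\ge j_0}f_s^{(j)}$ is a bounded function. The function $T^{w_j}y_j$ also vanishes outside $Z_j\se Z_{j+2}$, and so it tends to zero at every point. Summing \eqref{e9}, we get
$$T^{w_{j_0}}y_{j_0}=\sum_{s\in S}(1-T^s)f_s$$
everywhere. Translate the functions $f_s$ and the set $K$ by $-w_{j_0}$. By (S3) and \eqref{e3}, the difference $h-y_{j_0}$ is a finite sum of functions $(1-T^s)g$, where $s\in S$ and $g$ is a term. Adding these finitely many terms to the $f_s$, we obtain the required representation of $h$.

\medskip
{\bf V. The estimates.}
A point outside $K$ has a neighbourhood disjoint from some $Z_j$. This gives (a). The number of terms at stage $j$ is $O(\La^{-\sigma j}\rho^{-2\eta j})$, which gives (b).

To prove (c), first consider the stages with $\rho^j\le\de$. Their terms are supported in $Z_J$, where $J$ is the least such index, and $Z_J$ can be covered by $O(\de^{-\eta})$ cubes of side $\de$.

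The other stages that matter satisfy $\La^{j+1}\le\de<\rho^j$, and there are $O(1+\log(1/\de))$ of them. The terms of such a stage are supported in $O(\rho^{-2\eta j})=O(\de^{-2\eta})$ cubes of side $O(\rho^{bj})=O(\de^{b/m})$. Altogether we need $O(\de^{-n(1-b/m)-3\eta})$ cubes of side $\de$. This proves (c).
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s5}
We may assume that $\ep<1$ and, applying a homothety, that $A,B\su[0,2)^n$. Choose numbers $n-1<\kappa<\sigma<n$ such that $\udim\partial A<\kappa$ and $\udim\partial B<\kappa$. If $A$ and $B$ are convex, then we take $\sigma=n-1+\ep/2$. Let $d$ be given by Proposition \ref{p1} for $\sigma$ and $\ep/2$. Let $\la$ be a power of $\theta_d$, to be chosen small.

\medskip
{\bf I. The scheme.}
Each node will be labelled by a pair $(X,Y)$ of Jordan measurable subsets of $[0,2)^n$ of equal measure, and then $h_c=1_X-1_Y$. The root is $(A,B)$.

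Given $(X,Y)$, let $Q_i=q_i+[0,\la)^n$ $(i=1,\ldots,p)$ be the cubes of the grid $\la\zz^n$ that meet $X$. We list first those contained in $X$. Put $t_0=0$ and $t_i=\la^{-n}\vol(X\cap(Q_1\cup\ldots\cup Q_i))$, and define
\begin{align*}
X_i&=\la^{-1}\bigl((X\cap Q_i)-q_i\bigr),\\
H_i&=\bigl([t_{i-1},t_i)\times[0,1)^{n-1}\bigr)-\lfloor t_{i-1}\rfloor e_1 .
\end{align*}
These are subsets of $[0,2)^n$ of equal measure. If $Q_i\su X$, then $X_i=H_i=[0,1)^n$.

Suitable translates of the sets $\la X_i$ form a partition of $X$. Suitable translates of the sets $\la H_i$ form a partition of $\la H$, where $H=[0,t_p)\times[0,1)^{n-1}$. The translation vectors belong to a finite set $V\su\la\zz^n$ that is independent of $X$. Hence
$$1_X-1_{\la H}=\sum_{Q_i\not\su X}D_\la(1_{X_i}-1_{H_i})+\sum_{v\in V}(1-T^v)g_v,$$
where each $g_v$ is a signed sum of boundedly many functions $D_\la1_{X_i}$ and $D_\la1_{H_i}$.

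The same construction for $Y$ gives sets $Y_i$ and $H_i'$. It gives the same box $H$, since $\vol X=\vol Y$. Subtracting the two identities, we obtain (S3). The children of $(X,Y)$ are the pairs $(X_i,H_i)$ and $(H_i',Y_i)$ that come from cubes not contained in $X$ and $Y$, respectively. Condition (S1) is clear, and the number of children is bounded.

\medskip
{\bf II. The number of nodes.}
Every set occurring in a node of depth $j$ is either a box, or is obtained from $A$ or $B$ by $j$ successive cuttings $X\mapsto X_i$. In the latter case it is a translate of
$$\la^{-j}(A\cap Q^0\cap Q^1\cap\ldots\cap Q^j),$$
or of the same expression with $B$. Here $Q^0=[0,2)^n$, and $Q^i$ is a cube of a grid of mesh $\la^i$ determined by $Q^{i-1}$. In particular, every term of the scheme belongs to $\cF(\cR)$.

Call a node {\it rough} if the cutting that created it produced such a set, and $Q^0\cap\ldots\cap Q^j$ meets $\partial A$ (respectively $\partial B$). We can cover $\partial A\cup\partial B$ by $O(\la^{-\kappa j})$ half-open cubes of side $\la^j$. Each of them meets at most $2^n$ cubes of any grid of mesh $\la^i$, where $i\le j$. So there are $O(2^{nj}\la^{-\kappa j})$ rough nodes of depth $j$.

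Consider a child that is not rough, created from the set $X$ and the cube $Q_i$. Then $X\cap Q_i=J\cap Q_i$, where $J\su[0,2)^n$ is a box depending only on $X$. Indeed, either $X$ is itself a box, or we can take for $J$ the rescaled intersection of the cubes belonging to $X$, because a convex set that meets $A$ but not $\partial A$ is contained in $A$ (and likewise for $B$). As $Q_i\not\su X$, the cube $Q_i$ meets $\partial J$. Thus a node has at most $C_n\la^{1-n}$ children that are not rough, where $C_n$ depends only on $n$.

If $N_j$ is the number of nodes of depth $j$, then we have shown that
$$N_{j+1}\le C_n\la^{1-n}N_j+O\bigl((2^n\la^{-\kappa})^{j+1}\bigr).$$
Choose $\la$ so small that $2C_n\la^{1-n}\le\la^{-\sigma}$ and $2^n\la^{-\kappa}\le\la^{-\sigma}$. Then $N_j=O(\la^{-\sigma j})$, and (S2) holds.

\medskip
{\bf III. The pieces.}
Proposition \ref{p1} now gives \eqref{e1}. By (a), the level sets of the functions $f_s$ have their singular sets in $K$. If $A$ and $B$ are Borel, then so are these level sets.

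Suppose that $A$ and $B$ are convex. Then all sets in the scheme are convex. So a term of level $j$ is a signed sum of boundedly many indicator functions of convex sets of diameter $O(\la^j)$. If $\la^j>\de$, then the boundaries of these sets can be covered by $O((\la^j/\de)^{n-1})$ cubes of side $\de$. Since $\sigma+\ep/2=n-1+\ep$, it follows from (b) and (c) that the boundary of a level set of $f_s$ can be covered by
$$O(\de^{-(n-1+\ep)})+\sum_{j\colon\la^j>\de}O(\la^{-\ep j}\de^{1-n})=O(\de^{-(n-1+\ep)})$$
cubes of side $\de$.

Let $\cR^*$ be the family of bounded sets $X$ with $\udim(\sing_\cR X)\le\ep$. In the Borel case we also require $X$ to be Borel, and in the convex case we also require $\udim\partial X\le n-1+\ep$. The boundary of such a set is covered by its singular set and by the boundaries of countably many members of $\cR$, so it is a null set. Thus $\cR^*$ is an admissible ring. It contains $A$ and $B$, and $f_s\in\cF(\cR^*)$. By Lemma \ref{l1}, we have $A\sim_{\cR^*}B$. \hfill$\square$

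\medskip
Corollary \ref{c1} is the case of a disc and a square, with $\ep<1$ and with $K$ the union of the singular sets of the pieces.

\section{Polytopes}\label{s6}
We will use the following theorem of Jessen and Thorup \cite{JT} and Sah \cite{S}. The {\it Hadwiger invariants} are certain real valued, additive, translation invariant functions of polytopes. Each has a degree $q\in\{1,\ldots,n\}$, and satisfies $H(tP)=t^qH(P)$ for every $t>0$. The invariant of degree $n$ is the volume, and those of degree $n-1$ are the functions $\nu_u$. {\it If all Hadwiger invariants of two polytopes agree, then the first can be decomposed into nonoverlapping polytopes whose suitable translates form a decomposition of the second.}

To obtain exact partitions, we replace a polytope $P$ by the half-open set
$$P^\flat=\{x\colon x+(t,t^2,\ldots,t^n)\in P\text{ for all small }t>0\}.$$
No hyperplane contains more than $n$ points of such a curve. Hence the sets $P^\flat$, together with $\emptyset$, form an admissible ring $\cP$, and nonoverlapping polytopes give disjoint sets. Two elements of $\cF(\cP)$ that agree almost everywhere are equal, and $\cF(\cP)$ is invariant under $D_t$ for every $t>0$.

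The Hadwiger invariants extend additively to $\cF(\cP)$. By the theorem above, if all of them vanish on $g\in\cF(\cP)$, then
\begin{equation}\label{e10}
g\text{ is a finite sum of functions }(1-T^v)g_v,\text{ where }g_v\in\cF(\cP).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t3}]
(iii)$\Rightarrow$(i). A bounded set $X$ with $\cH^{n-1}(\partial X)<\infty$ has finite perimeter; see \cite[Chapter 3]{AFP}.

\smallskip
(i)$\Rightarrow$(ii). If $X$ has finite perimeter, then the distributional derivative $\partial_u1_X$ is a finite signed measure. Put
$$\nu_u(X)=-\sum_\Pi(\partial_u1_X)(\Pi),$$
where $\Pi$ runs through the hyperplanes orthogonal to $u$. These hyperplanes are disjoint, so the sum converges absolutely. The expression is linear in $1_X$ and translation invariant, and for polytopes it agrees with the earlier definition. This gives (ii).

\smallskip
(ii)$\Rightarrow$(iii). If $n=2$, then there are no further Hadwiger invariants, and the pieces can be polygons. Let $n\ge3$. We may assume that $\ep<1/2$. Put $\sigma=n-3/2$, let $d$ be given by Proposition \ref{p1}, and let $\theta=\theta_d$. We construct a scheme for $h=1_{A^\flat}-1_{B^\flat}$.

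Let $\zeta$ run through the complex roots of $z^d+2z-1$. From $1\le2|\zeta|+|\zeta|^d$ we get $|\zeta|\ge\theta$. The numbers $1/\zeta$ are the roots of the monic integer polynomial $z^d-2z^{d-1}-1$. Therefore
$$p(z)=\prod_{q=1}^{n-2}\prod_\zeta(z-\zeta^{-q})$$
is monic and has integer coefficients. Its roots have modulus at most $\theta^{-(n-2)}$, and they include $\theta^{-1},\ldots,\theta^{-(n-2)}$. Let $r=\deg p$. For a positive integer $\ell$ define the integers $a_{ik}$ by
$$z^{i+\ell}\equiv\sum_{k=0}^{r-1}a_{ik}z^k\pmod p\qquad(0\le i<r).$$
The matrix $(a_{ik})$ is the $\ell$th power of a matrix of spectral radius $\theta^{-(n-2)}$. So we can fix $\ell$ such that $\sum_k|a_{ik}|\le\la^{-\sigma}$ for every $i$, where $\la=\theta^\ell$.

Let $h_i=D_{\theta^{-i}}h$ $(0\le i<r)$. If $H$ is a Hadwiger invariant of degree $q\le n-2$, then $p(\theta^{-q})=0$ gives
$$H\Bigl(\sum_ka_{ik}D_\la h_k\Bigr)=\theta^{q\ell}\sum_ka_{ik}\theta^{-qk}H(h)=\theta^{-qi}H(h)=H(h_i).$$
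If $q=n-1$ or $q=n$, then both ends of this formula vanish by (ii). Thus, by \eqref{e10}, there are a finite set $V$ and functions $g_{i,v}\in\cF(\cP)$ such that
$$h_i=\sum_ka_{ik}D_\la h_k+\sum_{v\in V}(1-T^v)g_{i,v}\qquad(0\le i<r).$$
These identities define a scheme of ratio $\la$ and exponent $\sigma$. The root is labelled by $h_0=h$, and a node labelled by $\pm h_i$ has $|a_{ik}|$ children labelled by $\pm\operatorname{sgn}(a_{ik})h_k$ for every $k$.

Apply Proposition \ref{p1}. Only finitely many different functions occur in the scheme. So the set of discontinuities of a term of level $j$ has $\cH^{n-1}$-measure $O(\la^{(n-1)j})$. By (a), the boundary of a level set of $f_s$ is contained in the union of $K$ and of these sets. We have $\cH^{n-1}(K)=0$, and by (b) the total measure of the other sets is
$$\sum_jO\bigl(\la^{(n-1-\sigma-\ep)j}\bigr)=\sum_jO\bigl(\la^{(1/2-\ep)j}\bigr)<\infty .$$

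The bounded sets $X$ with $\cH^{n-1}(\partial X)<\infty$ and $\udim(\sing_\cP X)\le\ep$ form an admissible ring $\cR^*$, and we have shown that $f_s\in\cF(\cR^*)$. By Lemma \ref{l1}, $A^\flat\sim_{\cR^*}B^\flat$. Replace each piece by the closure of its interior. This changes the piece only by a null set and does not enlarge its boundary. We obtain (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Let $N$ be a large even integer. For a constant $c>0$, the interior of $A$ contains $cN^n$ disjoint cubes, each large enough to hold a translate of $A/N$ or of $-B/N$. So we can place $N^{n-1}/2$ translates of each of these two polytopes disjointly in the interior of $A$. Let $C$ be their union. Since $\nu_u(-P)=-\nu_u(P)$, we have
$$2\nu_u(C)=\nu_u(A)-\nu_u(B).$$
Let $A'$ be the union of the closure of $A\se C$ and of a translate of $-C$ disjoint from $A$. Then $\vol A'=\vol B$, and $\nu_u(A')=\nu_u(A)-2\nu_u(C)=\nu_u(B)$ for every $u$. Apply Theorem \ref{t3} to $A'$ and $B$. Split each piece according to the two parts of $A'$, and reflect the second part back onto $C$.
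\end{proof}

\begin{remark}\label{r2}
A ball and a cube are not equidecomposable with pieces of finite perimeter, even if all isometries are allowed. This follows from a version of the invariant used in \cite{DHK}. Let $r$ be the radius of the ball. For a set $X$ of finite perimeter consider
$$-\sum_\Sigma\int_\Sigma\langle{\bf n}_\Sigma,\nabla1_X\rangle,$$
where $\Sigma$ runs through the spheres of radius $r$, and ${\bf n}_\Sigma$ is the outer normal of $\Sigma$. The measure $|\nabla1_X|$ is finite and vanishes on $\cH^{n-1}$-null sets, in particular on the intersection of two distinct spheres. So the sum converges absolutely. It is additive and invariant under isometries. It is positive for the ball and zero for the cube.
\end{remark}

\section{Countable singular sets}\label{s7}
In this section we prove Theorem \ref{t2}. For a function $f$ let $\sing f$ be the set of points having no neighbourhood in which $f$ agrees with an element of $\cF(\cR)$. This set is compact, and it is empty if and only if $f\in\cF(\cR)$.

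By assumption, there are vectors $v_1,\ldots,v_k$ and a representation
\begin{equation}\label{e11}
1_A-1_B=\sum_{i=1}^k(1-T^{v_i})f_i
\end{equation}
in which $K=\bigcup_i\sing f_i$ is countable. Let $\beta$ be the least ordinal for which the Cantor--Bendixson derivative $K^{(\beta)}$ is empty. Choose the representation so that $\beta$ is minimal. If $\beta=0$, then Lemma \ref{l1} gives $A\sim_\cR B$.

Suppose $\beta>0$. By compactness, $\beta=\alpha+1$ for some $\alpha$, and $Z=K^{(\alpha)}$ is finite. Call a function $f$ {\it small} if $\sing f$ is countable and $(\sing f)^{(\alpha)}=\emptyset$. Since derivatives commute with finite unions of closed sets, the small functions form a translation invariant group containing $\cF(\cR)$.

Consider the finite directed multigraph having an edge $(z,i)$ from $z$ to $z+v_i$ for every $z\in Z$ and every $i$. Let $Q$ be a small box centred at $0$, and put
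$$\phi(p,i)=1_Q\cdot T^{-p}f_i\qquad(p\in\rr^n).$$
If $p\notin Z$ is fixed and $Q$ is small enough, then $\phi(p,i)$ is small. Choose $Q$ such that this holds for each of the finitely many points $p\notin Z$ used below, and such that the boxes $z+Q$ $(z\in Z)$ are disjoint. Then the functions
$$f_i-\sum_{z\in Z}T^z\phi(z,i)$$
are small as well.

Let $p$ be a vertex of the graph. Restricting \eqref{e11} to $p+Q$, we find that $\sum_i(\phi(p,i)-\phi(p-v_i,i))\in\cF(\cR)$. Thus, modulo small functions, the total value of $\phi$ on the edges leaving $p$ equals its total value on the edges entering $p$. In other words, $\phi$ is a circulation modulo small functions.

Choose a spanning forest of the graph. Using the fundamental cycles, we obtain an exact circulation $\psi$, with functions as values, that agrees with $\phi$ on every edge outside the forest. Modulo small functions, $\phi-\psi$ is a circulation supported on a forest, and hence it is zero. Therefore the functions
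$$f_i'=f_i-\sum_{z\in Z}T^z\psi(z,i)$$
are small. Since $\psi$ is a circulation, we have $\sum_i(1-T^{v_i})\sum_zT^z\psi(z,i)=0$. So \eqref{e11} also holds with $f_i'$ in place of $f_i$. This contradicts the minimality of $\beta$. \hfill$\square$

\begin{remark}
An uncountable compact set contains a Cantor set. So, by Theorem \ref{t2}, if $A\sim_\cR B$ fails in Theorem \ref{t1}, then the singular set of some piece contains a Cantor set. In our construction the number of pieces depends on $\ep$. We do not know whether the singular sets can have dimension $0$.
\end{remark}

\end{document}
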